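\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\sn}{\smallskip\noindent}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\bn}{\bigskip\noindent}
\newcommand{\qed}{\hfill$\square$}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hgt}{\mathrm{ht}}

\title{\bf Hypoelliptic Operators and Spectral Triples\\ on All Quantum Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

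\begin{abstract}\noindent
Let $G_q/L_q$ be a quantum flag manifold of any Lie type, where $0<q<1$. We prove a quantum version of the Helffer--Nourrigat theorem: an invariant differential operator satisfies maximal estimates in all Sobolev norms if its symbol is injective in the nondegenerate unitary modules of a contraction of $U_q(\mathfrak g)$. We deduce that the quantum Bernstein--Gelfand--Gelfand complex defines an equivariant spectral triple on $G_q/L_q$. This triple has the index pairing of the Dolbeault operator and obeys a logarithmic Weyl law with the classical dimension. First order differential operators cannot achieve this unless the flag manifold is irreducible. On $G_q$ itself no matrix over $U_q(\mathfrak g)$ defines a spectral triple, even with commutators twisted by a group-like element.
\end{abstract}
Subj. Class.: Quantum groups, Non-commutative geometry, Hypoelliptic operators

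\bn
{\bf 1. Introduction}

\mn
A quantum group carries two kinds of differential geometry. In Woronowicz's theory of covariant calculi \cite{Wo} the tangent vectors lie in the dual Hopf algebra, and invariant differential operators are matrices over $U_q(\mathfrak g)$. In Connes' theory \cite{Co} the geometry is encoded by a spectral triple, or $K$-cycle. This is a self-adjoint operator with compact resolvent which has bounded commutators with the coordinate functions. Schm\"udgen \cite{Sch} asked whether the first kind of geometry can be described by the second. He showed that it cannot for the three standard calculi on $SU_q(2)$.

Positive answers came from quantum flag manifolds, starting with the Podle\'s sphere \cite{DS}. The {\it irreducible} ones, which deform the Hermitian symmetric spaces, have the de Rham complex of Heckenberger and Kolb \cite{HK1}, and Kr\"ahmer \cite{Kr} found Dirac operators with bounded commutators on them. The hard axiom is the compactness of the resolvent. To our knowledge the published cases are the projective spaces \cite{DD,DOS} and the irreducible flag manifold of type $B_2=C_2$ \cite{Ma,DOW}. They rest on explicit spectra or on formulas of Parthasarathy type. Beyond the irreducible case, Voigt and Yuncken \cite{VY} obtained bounded Fredholm modules for the full flag manifold of $SU_q(3)$ from the Bernstein--Gelfand--Gelfand (BGG) complex. Abstract pseudodifferential calculi for quantum groups are studied in \cite{MY}. The triples of Neshveyev and Tuset \cite{NT} exist in all types, but they are of a different nature: they come from the classical Dirac operator by a Drinfeld twist and have its spectrum.

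What has been missing is a criterion of ellipticity which does not require the computation of a spectrum. Theorem 1 below is such a criterion, valid on every quantum flag manifold. It is the analogue of Rockland's criterion, proved classically by Helffer and Nourrigat \cite{HN}. Theorem 2 applies it to the BGG complex. The result is a $0^+$-summable equivariant spectral triple of index one on {\it every} quantum flag manifold, irreducible or not, together with its eigenvalue asymptotics. In the non-irreducible case the Dirac operator involves differential operators of higher order, normalized by powers of a sub-Laplacian. Theorem 3 shows that first order operators do not suffice there, and that on the group $G_q$ no order suffices.

The use of the BGG complex follows \cite{VY,DOW}. The way we normalize it is modelled on the classical constructions of Dave and Haller \cite{DH} and of Fries, Goffeng and Masters \cite{FGM}. The proof of Theorem 1 combines the method of limit operators \cite{RRS} with an induction over central elements, as in \cite{HN}. We have no pseudodifferential calculus at our disposal, as is assumed in the abstract theorem of \cite{Mo}. The main new point is that the homogeneous parts of one Casimir element become central one after another at high frequency, and that their spectral projections almost preserve the frequency (Lemmas 3, 6 and 7).

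Section 2 defines differential operators and symbols. Section 3 introduces the Casimir element, the Sobolev norms and the BGG complex. The theorems are stated in Section 4 and illustrated in Section 5. Section 6 treats high frequency limits, and Section 7 completes the proofs.

Throughout $0<q<1$. We write $\Delta(x)=x_{(1)}\otimes x_{(2)}$, and $S$ and $\varepsilon$ for the antipode and the counit. The letter $C$ denotes positive constants which may change from line to line.

\bn
{\bf 2. Invariant differential operators and their symbols}

\mn
Let $G$ be a simply connected simple compact Lie group with simple roots $\alpha_1,\dots,\alpha_r$, weight lattice $P$ and Weyl group $W$. Let $\rho$ be half the sum of the positive roots. Short roots satisfy $(\alpha,\alpha)=2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Our reference for quantum groups is \cite{KS}. The Hopf $\ast$-algebra $U=U_q(\mathfrak g)$ is generated by elements $E_i$, $F_i=E_i^\ast$ and a group of self-adjoint group-like elements $K_\eta$, $\eta\in\frac12P$. They satisfy the quantum Serre relations and
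\begin{gather*}
K_\eta E_i=q^{(\eta,\alpha_i)}E_iK_\eta,\qquad
[E_i,F_j]=\delta_{ij}\frac{K_{\alpha_i}-K_{-\alpha_i}}{q_i-q_i^{-1}},\\
\Delta(E_i)=E_i\otimes K_{\alpha_i/2}+K_{-\alpha_i/2}\otimes E_i .
\end{gather*}
Let $U=U^-\otimes U^0\otimes U^+$ be the triangular decomposition. For a word $I=(i_1,\dots,i_k)$ put $|I|=k$, $E_I=E_{i_1}\cdots E_{i_k}$, $F_I=F_{i_1}\cdots F_{i_k}$ and $\beta_I=\alpha_{i_1}+\dots+\alpha_{i_k}$.

Fix a proper subset $\Sigma$ of $\{1,\dots,r\}$, with Levi subgroup $L\subseteq G$. Let $U_L$ be generated by all $K_\eta$ and by $E_i,F_i$, $i\in\Sigma$. We call the generators $E_j,F_j$ with $j\notin\Sigma$ {\it horizontal}. Define a linear form $\ell$ by $\ell(\alpha_i)=0$ for $i\in\Sigma$ and $\ell(\alpha_j)=1$ for $j\notin\Sigma$. Let $\Phi$ be the set of roots with $\ell(\alpha)>0$, so that $\dim G/L=2|\Phi|$. The flag manifold $G/L$ is irreducible if $\ell=1$ on $\Phi$.

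Apart from the Verma modules in Subsection 3.3, all modules over $U$ or $U_L$ are algebraic direct sums of finite-dimensional weight modules with weights in $P$. They carry inner products which make them $\ast$-representations. The simple $U$-module $V_\lambda$ has the unit highest weight vector $v_\lambda$. A {\it type} is an isomorphism class of simple $U_L$-modules. A weight vector is {\it singular} if all $E_i$ annihilate it, and {\it $L$-singular} if those with $i\in\Sigma$ do.

The coordinate algebra $\A=\Oo(G_q)=\bigoplus_\lambda V_\lambda^\ast\otimes V_\lambda$ is a $U$-module for $x\triangleright a=a_{(1)}\langle x,a_{(2)}\rangle$ and $\langle a,b\rangle=h(a^\ast b)$, where $h$ is the Haar state. Its $U_L$-invariants form the algebra $\B=\Oo(G_q/L_q)$. For a finite-dimensional $U_L$-module $Z$ we put
$$
\Gamma(Z,V)=\Hom_{U_L}(Z,V)\subseteq\Hom(Z,V)=V^{\dim Z},\qquad \Gamma(Z)=\Gamma(Z,\A),
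$$
where an orthonormal basis of $Z$ is used. Thus $\Gamma(Z)$ is the space of sections of a homogeneous vector bundle. It is the orthogonal sum of the finite-dimensional {\it blocks} $V_\lambda^\ast\otimes\Gamma(Z,V_\lambda)$. On its completion $L^2(Z)$ the algebra $\B$ acts by left multiplication and $G_q$ acts by left translation.

Let $U_{a,b}$ be the span of the elements $F_IK_\eta E_J$ with $\ell(\beta_I)=a$ and $\ell(\beta_J)=b$. These spaces are $U_L$-bimodules, $U$ is their direct sum, and
$$
U_{a,b}\,U_{a',b'}\subseteq{\textstyle\bigoplus_{k\ge0}}\,U_{a+a'-k,\,b+b'-k}.
$$
Only $k=0$ occurs if $b=0$ or $a'=0$. We filter $U$ by $U_{\le m}=\bigoplus_{a+b\le m}U_{a,b}$. The associated graded $\ast$-algebra $\Ss$ is called the {\it symbol algebra}. It is the vector space $U$ with the product which retains only the term $k=0$. In $\Ss$ we have
\begin{equation}\label{contr}
[E_j,F_i]=[E_i,F_j]=0\quad\mbox{for } j\notin\Sigma\mbox{ and all } i.
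\end{equation}

The parabolic subalgebra $\Pp=\bigoplus_bU_{0,b}$ is a subalgebra of both $U$ and $\Ss$. Let $Y$ be the $U_L$-module generated by the elements $E_jK_{-\alpha_j/2}$, $j\notin\Sigma$, under the adjoint action $x_{(1)}yS(x_{(2)})$. Let $\Nn=\bigoplus_b\Nn_b$ be the graded algebra generated by $Y$. We use the following standard facts on this quantum nilradical \cite{Ke,Ra,DKP}. The space $Y$ is finite-dimensional and $U_LY=YU_L$. The algebra $\Nn$ is noetherian and is spanned by weight vectors from the spaces $U^+_\beta K_{-\beta/2}$. Finally, $\Pp$ is the smash product $\Nn\otimes U_L$.

A {\it differential operator of order $\le m$} from $Z$ to $Z'$ is given by a matrix over $U_{\le m}$. For each $U$-module $V$ we apply the matrix to $\Gamma(Z,V)$ and project orthogonally onto $\Gamma(Z',V)$. Since $U_LY=YU_L$ and $U_LY^\ast=Y^\ast U_L$, an element of $U$ or $\Ss$ maps each type into finitely many types. On finitely many types the projection is given by a fixed matrix over $U_L$, by the density theorem. Hence differential operators are closed under products and adjoints. They preserve the blocks.

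It is necessary to allow components of different orders. A {\it grading} of $Z$ is a self-adjoint $U_L$-endomorphism $\theta$ with integer eigenvalues. An operator $Q$ from $Z$ to $Z'$ has {\it order $(\theta,\theta')$} if its component from the eigenspace $\theta=a$ to the eigenspace $\theta'=b$ has order $\le a-b$. Its {\it symbol} $\sigma(Q)$ is the matrix of the classes of degree $a-b$ in $\Ss$.

A {\it unitary $\Ss$-module} is a $\ast$-representation $M$ of $\Ss$ on an inner product space which is a $U_L$-module in the above sense. The symbol acts from $\Gamma(Z,M)$ to $\Gamma(Z',M)$ by the same rule as before, compatibly with products and adjoints. We call $M$ {\it nondegenerate} if no nonzero submodule is annihilated by all horizontal generators. We say that $Q$ satisfies the {\it Rockland condition} if $\sigma(Q)$ is injective on $\Gamma(Z,M)$ for every nondegenerate unitary $\Ss$-module $M$.

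Indices will be computed by the argument of Bott \cite{Bo}.

\mn
{\bf Lemma 1.} {\it Consider an even equivariant spectral triple over $\B$ on $L^2(Z^+)\oplus L^2(Z^-)$. Its equivariant index pairing with $\Gamma(Z')$ contains $V_\lambda^\ast$ with multiplicity
$$\dim\Gamma(Z'\otimes Z^+,V_\lambda)-\dim\Gamma(Z'\otimes Z^-,V_\lambda).$$
In particular this number vanishes for all but finitely many $\lambda$.}

\mn
{\bf Proof.} The right $\B$-module $\Gamma(Z')$ is equivariant, finitely generated and projective. Multiplication identifies $\Gamma(Z')\otimes_\B\Gamma(Z^\pm)$ with $\Gamma(Z'\otimes Z^\pm)$. So the pairing is the index of an equivariant Fredholm operator between completions of these two spaces, and it can be computed block by block.\qed

\bn
{\bf 3. Preliminaries on quantum flag manifolds}

\mn
{\bf 3.1. A Casimir element}

\sn
For our coproduct the universal $R$-matrix is
$\mathcal R=\mathcal K\sum_\beta(K_{\beta/2}\otimes K_{-\beta/2})\Theta_\beta$.
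Here $\mathcal K$ acts by $q^{(\mu,\mu')}$ on tensors of weights $\mu,\mu'$, and $\Theta_\beta\in U^+_\beta\otimes U^-_{-\beta}$. Further $\Theta_0=1$, and $\Theta_{\alpha_i}$ is a nonzero multiple of $E_i\otimes F_i$. As $\mathcal R^\ast\mathcal R$ commutes with $\Delta(U)$, its partial quantum trace
$\Omega=(\id\otimes\Tr_{V_\rho})((1\otimes K_{2\rho})\mathcal R^\ast\mathcal R)$
is central in $U$. In an orthonormal weight basis of $V_\rho$ it becomes a finite sum
\begin{equation}\label{cas}
\Omega=\sum\nolimits_a l_a^\ast l_a,\qquad l_a=z_aK_{\omega_a+\beta_a/2},\quad z_a\in U^+_{\beta_a},
\end{equation}
where $\omega_a$ and $\omega_a+\beta_a$ are weights of $V_\rho$. Thus $\hgt\,\beta_a\le m_0:=\hgt(2\rho)$. For every $i$ some $z_a$ is a nonzero multiple of $E_i$. The terms with $\beta_a=0$ act on vectors of weight $\kappa$ by
$$
\Omega(\kappa)=\sum\nolimits_\omega q^{2(\omega,\kappa+\rho)},
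$$
where $\omega$ runs over the weights of $V_\rho$ with multiplicities. Hence $\Omega$ acts on $V_\lambda$ by $\Omega(\lambda)$.

\mn
{\bf Lemma 2.} {\it There is a constant $C$, depending only on $G$ and $q$, such that for any vector $y$ of weight $\kappa$ in any $U$-module the squared distance from $y$ to the singular vectors of weight $\kappa$ is at most}
$$
C\sum\nolimits_{1\le|I|\le m_0}q^{(\kappa,\beta_I)}\|E_Iy\|^2 .
$$

\sn
{\bf Proof.} If $(\kappa,\alpha_i)<0$ for some $i$, then $\|E_iy\|\ge\|y\|$ and we are done. Let $\kappa$ be dominant. In the derivative of the function $\Omega(\cdot)$ at $\kappa$ in the direction $\alpha_i$ we pair $\omega$ with $s_i\omega$. A pair with $(\omega,\alpha_i)<0$ contributes
$$
2|\log q|\,|(\omega,\alpha_i)|\,\big(q^{2(\omega,\kappa+\rho)}-q^{2(s_i\omega,\kappa+\rho)}\big)\ \ge\ 2|\log q|(1-q^2)\,q^{2(\omega,\kappa+\rho)} .
$$
One such pair has $\omega=-\rho$. The function $\Omega(\cdot)$ is convex, so $\Omega(\lambda)-\Omega(\kappa)\ge C^{-1}q^{-2(\rho,\kappa)}$ whenever $\lambda-\kappa$ is a nonzero sum of simple roots. The component of $y$ in the $V_\kappa$-isotypic subspace is singular. Therefore the squared distance is at most
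$$
Cq^{2(\rho,\kappa)}\langle y,(\Omega-\Omega(\kappa))y\rangle=C\sum\nolimits_{\beta_a\ne0}q^{2(\rho+\omega_a,\kappa)}q^{(\beta_a,\kappa)}\|z_ay\|^2 .
$$
It remains to note that $(\rho+\omega_a,\kappa)\ge0$.\qed

\mn
Put $c_k=\sum_{\ell(\beta_a)=k}l_a^\ast l_a\in U_{k,k}$. The products here are the same in $U$ and in $\Ss$. Each $c_k$ commutes with $U_L$, because $\Omega$ does. Let $\mathcal I_k$ be the two-sided ideal of $\Ss$ generated by all $l_a$ and $l_a^\ast$ with $\ell(\beta_a)>k$. Then $\mathcal I_{m_0}=0$, and $\mathcal I_0$ is the ideal generated by the horizontal generators.

\mn
{\bf Lemma 3.} {\it For $k\ge1$ the element $c_k$ is central in $\Ss/\mathcal I_k$. If a vector $v$ of a unitary $\Ss$-module satisfies $\mathcal I_kv=0$ and $c_kv=0$, then $\mathcal I_{k-1}v=0$.}

\mn
{\bf Proof.} Let $j\notin\Sigma$. For $\ell(\beta_a)=k+1$ let $y_a$ be the $U_{k,0}$-component of the product $E_jl_a^\ast$ taken in $U$. The $U_{k,k+1}$-component of the equation $E_j\Omega=\Omega E_j$ says that
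$$
E_jc_k-c_kE_j=-\sum\nolimits_{\ell(\beta_a)=k+1}y_al_a\quad\mbox{in }\Ss .
$$
This and its adjoint give the first assertion. It follows that $c_k$ vanishes on the submodule $\Ss v$. Hence all $l_a$ with $\ell(\beta_a)=k$ vanish there, and so do their adjoints.\qed

\mn
We call $c_1$ the {\it sub-Laplacian}. On each $\Gamma(Z)$ we define $\Lambda=(1+c_1)^{1/2}$ block by block.

\mn
{\bf 3.2. Frequencies and Sobolev norms}

\sn
Fix a dominant weight $\varpi$ such that $(\varpi,\cdot)$ is a positive multiple of $\ell$. Define $\tau\in(0,1)$ by $q^{(\varpi,\beta)}=\tau^{\ell(\beta)}$. For $n\ge0$ we write $\nu=n\varpi$ and $\nu_i=(\nu,\alpha_i^\vee)$. Thus $\nu_i=0$ for $i\in\Sigma$, and $\nu_i\ge n$ otherwise. Every $U$-module $V$ is the increasing union of the $U_L$-submodules
$$
V^{(n)}=\{u\in V:\ E_j^{\nu_j+1}U_Lu=0\mbox{ for all }j\notin\Sigma\}.
$$
Put $V^{(n)}=0$ for $n<0$. Let $\pi_n$ be the projection onto $V^{(n)}\ominus V^{(n-1)}$, and let $N=\sum n\pi_n$. We think of $\tau^{-N}$ as the frequency and define the {\it Sobolev norms}
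$$
\|u\|_s=\|\tau^{-sN}u\|,\qquad s\in\mathbb R .
$$
As $N$ commutes with $U_L$ and with all $U$-module maps, it acts on $\Gamma(Z)$ and preserves the blocks. For a grading $\theta$ we put $\|\varphi\|_{s+\theta}=\|\tau^{-(s+\theta)N}\varphi\|$. A linear map $T$ has {\it analytic order $m$} if $\|T\varphi\|_s\le C_s\|\varphi\|_{s+m}$ for all $s$.

\mn
{\bf Lemma 4.} {\it The constants below do not depend on $V$ or $n$.

\sn
{\rm(i)} If $u\in V^{(n)}$ has weight $\mu$ and $j\notin\Sigma$, then $\|(F_jE_j)^ku\|\le(C_\mu\tau^{-2n})^k\|u\|$ for all $k$.

\sn
{\rm(ii)} For $x\in U_{\le m}$ there is $b$ such that $\pi_{n'}x\pi_n=0$ for $|n-n'|>b$. On each fixed type, $\|x\pi_n\|\le C\tau^{-mn}$.

\sn
{\rm(iii)} A differential operator $Q$ of order $\le m$ has analytic order $m$, and $[Q,f]$ has analytic order $m-1$ for all $f\in\B$.}

\mn
{\bf Proof.} On the simple $U_{q_j}(sl_2)$-module of highest weight $k$ the operators $E_j$ and $F_j$ have norm at most $Cq_j^{-k/2}$. The vector $u$ in (i) lies in a sum of such modules with $k\le(\mu,\alpha_j^\vee)+2\nu_j$, and $q_j^{\nu_j}=\tau^n$. This gives (i) and the bound $\|E_ju\|+\|F_ju\|\le C_\mu\tau^{-n}\|u\|$.

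For each $y\in U$ there is $b$ such that $E_j^{k+b}y\in UE_j^k$ for all $k$. For generators this follows from the defining relations, and the property passes to sums and products. Moreover $U_Lx\subseteq XU_L$ for some finite-dimensional space $X\subseteq U$. Hence $xV^{(n)}\subseteq V^{(n+b)}$ for some $b$. The same holds for $x^\ast$, which proves the first part of (ii). The second part follows by applying the generators in a word one at a time.

The first assertion of (iii) follows from (ii). The $q$-binomial formula for $\Delta(E_j^k)$ gives $\A^{(n)}\A^{(n')}\subseteq\A^{(n+n')}$. So left multiplication by $a\in\A$, which is bounded and has the adjoint $a^\ast$, changes $N$ by a bounded amount. Thus it has analytic order $0$. For $x\in U_{\le m}$ we have $\Delta(x)\in U_L\otimes U_{\le m}+U\otimes U_{\le m-1}$. Since $U_L$ acts on $f$ by the counit, $[x,f]$ is a finite sum of operators $ax'$ with $a\in\A$ and $x'\in U_{\le m-1}$. The projection onto $\Gamma(Z')$ commutes with $f$ and $N$, so (iii) follows.\qed

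\mn
The filtration has a second description, which is the quantum form of a classical fact \cite{PRV}. Let $u\in V$ be $L$-singular of weight $\mu$, and put $\kappa=\mu+\nu$. Then $u\in V^{(n)}$ if and only if $E_i^{\nu_i+1}u=0$ for all $i$. We say that a vector of weight $\nu-\beta$ in $V_\nu$ has {\it depth} $\ell(\beta)$. As in the classical case, such a $\beta$ is a sum of roots from $\Phi$, so $\hgt\,\beta\le C\ell(\beta)$. Because $V_\nu=U^-/\sum_iU^-F_i^{\nu_i+1}$, the formula
\begin{equation}\label{psi}
\Psi(F_Iv_\nu)=(-1)^{|I|}q^{(\kappa/2+\rho,\beta_I)}E_Iu
\end{equation}
defines an antilinear map on the vectors of depth $\le n$. If $u\in V^{(n)}$, it is defined on all of $V_\nu$. Put
$$
\xi_j=\sum\nolimits_y\Psi(y)\otimes y\in V\otimes V_\nu ,
$$
where $y$ runs over an orthonormal weight basis in depth $j$. Then $\xi_0=u\otimes v_\nu$ and, as long as both sides are defined,
\begin{equation}\label{rec}
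(E_i\otimes1)\xi_j=-q^{-(\kappa/2+\rho,\alpha_i)}(1\otimes E_i)\xi_{j+\ell(\alpha_i)} .
\end{equation}
For any vector $\xi=\sum\xi_j$ of weight $\kappa$, decomposed by the depth of the second factor, the equations (\ref{rec}) say precisely that $\Delta(E_i)\xi=0$ for all $i$. They determine $\xi$ from $\xi_0$ through (\ref{psi}). Hence $u\mapsto\xi$ is a bijection from the $L$-singular vectors of weight $\mu$ in $V^{(n)}$ onto the singular vectors of weight $\kappa$ in $V\otimes V_\nu$. For a simple module $Z$ of highest weight $\mu$ we obtain
\begin{equation}\label{dim}
\dim\Gamma(Z,\A^{(n)})=\sum\nolimits_\lambda\dim V_\lambda\cdot[V_\lambda\otimes V_\nu:V_\kappa]=\dim V_{n\varpi+\mu}\cdot\dim V_{n\varpi}.
\end{equation}
The right-hand side is read as $0$ if $n\varpi+\mu$ is not dominant.

\mn
{\bf 3.3. The BGG complex}

\sn
Let $W^\Sigma$ be the set of shortest representatives of the cosets in $W_L\backslash W$, and let $|w|$ denote the length. For $w\in W^\Sigma$ let $Y_w$ be the simple $U_L$-module of lowest weight $\rho-w\rho$. Heckenberger and Kolb \cite[Section 3.4]{HK2} proved, for every $q$ which is not a root of unity, that the trivial $U$-module has a resolution whose $k$-th term is the sum of the generalized Verma modules with highest weights $w\rho-\rho$, $w\in W^\Sigma$, $|w|=k$.

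We apply the automorphism $E_i\leftrightarrow F_i$, $K_\eta\mapsto K_{-\eta}$ and restrict to $\Pp$. Then we tensor with a nonzero finite-dimensional $U_L$-module $Z$, on which the horizontal $E_j$ act as zero. By the tensor identity the result is a resolution $\X_\bullet\to Z$ of graded $\Pp$-modules, where
$$
\X_k=\Pp\otimes_{U_L}Z_k=\Nn\otimes Z_k,\qquad Z_k={\textstyle\bigoplus_{w\in W^\Sigma,\,|w|=k}}\,Y_w\otimes Z,
$$
and $Y_w\otimes Z$ has degree $\ell(\rho-w\rho)$. We put $Z_\bullet=\bigoplus_kZ_k$, with orthogonal summands $Y_w\otimes Z$. Define a grading $e$ of $Z_\bullet$ by
$$
e=e(w):=\ell(\rho-w\rho)-|w|\quad\mbox{on }Y_w\otimes Z .
$$
As $\rho-w\rho$ is a sum of $|w|$ roots from $\Phi$, we have $e\ge0$.

For every $U$-module or $\Ss$-module $M$ we get a complex $\Gamma(Z_\bullet,M)=\Hom_\Pp(\X_\bullet,M)$. We denote its differential by $\dd$ in both cases. The component of $\dd$ from $w$ to $w'$ is a matrix over $U_{0,b}$ with $b=1+e(w')-e(w)$. It is therefore a differential operator of order $\le b$, whose symbol is the corresponding component of $\dd$ on $\Ss$-modules.

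The next lemma is in the spirit of the Casselman--Osborne theorem \cite{CO}.

\mn
{\bf Lemma 5.} {\it Let $k\ge1$, and let $M$ be a unitary $\Ss$-module with $\mathcal I_kM=0$. Then every cohomology class of $\Gamma(Z_\bullet,M)$ is annihilated by a power of $c_k$.}

\mn
{\bf Proof.} Put $\mathcal T=\Ss/\mathcal I_k$ and $c=c_k$. Every generator of $\Ss$ lies in $X\Nn$ for a finite-dimensional graded space $X$ with $\Nn X\subseteq X\Nn$. For generators of $\Pp$ we take a subcoalgebra of $U_L$. For a horizontal $F_j$ we take $X=\C F_j$, which is possible by (\ref{contr}). The property passes to sums and products. Hence $\mathcal T$ is a directed union of graded $\Nn$-bimodules $\mathcal T'$ which are finitely generated as right modules.

The homology of $\mathcal T'\otimes_\Nn\X_\bullet$ is $\mathrm{Tor}^\Nn(\mathcal T',Z)$. It is finite-dimensional because $\Nn$ is noetherian. Being a graded left $\Nn$-module, it is annihilated by $\Nn_b$ for large $b$. Since $c^j\in\Ss\Nn_{jk}$, every homology class of $\mathcal T\otimes_\Nn\X_\bullet$ is annihilated by a power of the central element $c$. So $\mathcal T[c^{-1}]\otimes_\Nn\X_\bullet$ is a finite exact complex of free $\mathcal T[c^{-1}]$-modules, and hence it is contractible. It follows that $\Hom_\Nn(\X_\bullet,M[c^{-1}])$ is exact.

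This is a complex of semisimple $U_L$-modules for the action $(x\varphi)(y)=x_{(2)}\varphi(S^{-1}(x_{(1)})y)$. Therefore its invariant part $\Gamma(Z_\bullet,M)[c^{-1}]$ is also exact, which is the assertion.\qed

\bn
{\bf 4. Main results}

\mn
In Theorems 1 and 2 the group $G$, the proper subset $\Sigma$ and the number $q\in(0,1)$ are arbitrary. The first theorem is the regularity criterion.

\mn
{\bf Theorem 1.} {\it Let $Q:\Gamma(Z)\to\Gamma(Z')$ be a differential operator of order $(\theta,\theta')$ which satisfies the Rockland condition. For every real $s$ there is a constant $C$ such that
\begin{equation}\label{main}
\|\varphi\|_{s+\theta}\le C\,\|Q\varphi\|_{s+\theta'}
\end{equation}
for all $\varphi\in\Gamma(Z)$ orthogonal to a certain finite set of blocks. Moreover, the norms $\|\varphi\|_s$ and $\|\Lambda^s\varphi\|$ on $\Gamma(Z)$ are equivalent.}

\mn
By Lemma 4(iii) the reverse inequality also holds, so the gain of regularity in (\ref{main}) is maximal.

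Now consider the BGG complex $\Gamma(Z_\bullet)$, graded by the parity of $k$. We define
\begin{equation}\label{dirac}
\delta=\Lambda^{-e}\,\dd\,\Lambda^{e},\qquad D=\delta+\delta^\ast .
\end{equation}
Then $\delta^2=0$. The operator $D$ is odd and equivariant. It is essentially self-adjoint, since it is symmetric and preserves the blocks.

\mn
{\bf Theorem 2.} {\it For every nonzero finite-dimensional $U_L$-module $Z$, the triple $(\B,L^2(Z_\bullet),D)$ is an even $G_q$-equivariant spectral triple. It has the following properties.

\sn
{\rm(i)} The number of eigenvalues of $|D|$ in $[0,R]$, counted with multiplicity, is asymptotic to
$$
\dim Z_\bullet\cdot\prod_{\alpha\in\Phi}\frac{\ell(\alpha)^2}{(\rho,\alpha)^2}\cdot\Big(\frac{\log R}{|\log q|}\Big)^{\dim G/L}\qquad(R\to\infty).
$$
In particular the resolvent of $D$ belongs to every Schatten class.

\sn
{\rm(ii)} Its equivariant index pairing with each homogeneous vector bundle equals that of the Dolbeault operator of $G/L$ twisted by the bundle defined by $Z$. For $Z=\C$ the index of $D$ is $1$.}

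\mn
The last theorem explains why we use higher order operators, and why we work on flag manifolds rather than on the group.

\mn
{\bf Theorem 3.} {\it {\rm(i)} Suppose that $G/L$ is not irreducible. Then no symmetric differential operator of order $\le1$ on a nonzero space $\Gamma(Z)$ has compact resolvent.

\sn
{\rm(ii)} Let $D=D^\ast\in U\otimes M_k(\C)$ have compact resolvent on $L^2(G_q)\otimes\C^k$, and let $\eta\in\frac12P$. Then there is $a\in\A$ for which $(Da-(K_\eta\triangleright a)D)(D+{\rm i})^{-1}$ does not extend to a compact operator.}

\mn
Part (i) is a quantum counterpart of Hasselmann's theorem on horizontal Dirac operators \cite{Ha}. Part (ii) complements \cite[Theorem 3]{Sch}. It applies in every rank to all polynomials in the tangent vectors of any calculus whose tangent space lies in $U$. It excludes bounded commutators, bounded $K_\eta$-twisted commutators in the sense of \cite{CM}, and commutators which are merely of lower order than $D$.

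\bn
{\bf 5. Examples}

\mn
The smallest non-irreducible example is the full flag manifold of $SU_q(3)$. Here $\Sigma$ is empty. Let $Z=\C$, and let $\A_\mu$ be the weight spaces of $\A$. The BGG complex is
$$
\A_0\xrightarrow{\ \dd_0\ }\A_{\alpha_1}\oplus\A_{\alpha_2}\xrightarrow{\ \dd_1\ }\A_{2\alpha_1+\alpha_2}\oplus\A_{\alpha_1+2\alpha_2}\xrightarrow{\ \dd_2\ }\A_{2\alpha_1+2\alpha_2}.
$$
With $[2]=q+q^{-1}$ and suitable bases its differentials are
$$
\dd_0=\begin{pmatrix}E_1\\E_2\end{pmatrix},\quad
\dd_1=\begin{pmatrix}E_2E_1-[2]E_1E_2&E_1^2\\E_2^2&E_1E_2-[2]E_2E_1\end{pmatrix},\quad
\dd_2=(E_2,\ E_1).
$$
The values of $e$ in the four degrees are $0,0,1,1$. So $\delta$ has the components $\dd_0$, $\Lambda^{-1}\dd_1$ and $\Lambda^{-1}\dd_2\Lambda$. The counting function of $|D|$ is asymptotic to $6(\log R/|\log q|)^6$.

If $G/L$ is irreducible, then $e=0$ and $D=\dd+\dd^\ast$. For $Z=\C$ this is the Dolbeault--Dirac operator of the Heckenberger--Kolb calculus \cite{HK3,DOW}. For $G=SU(2)$ and $Z$ of weight $-\rho$ it is the operator of \cite{DS}.

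\mn
{\bf Remark 1.} Let $Z=\C$ and let $\Sigma$ be arbitrary. Then $Z_1\cong Y$ and $(\dd f)(y)=y\triangleright f$. Since $\Delta(y)\in y\otimes1+U_L\otimes Y$, the map $\dd:\B\to\Gamma(Y)$ is a derivation. It defines a finite-dimensional covariant first order calculus. As $e=0$ in degrees $0$ and $1$, the component of $[D,f]$ from degree $0$ to degree $1$ is multiplication by $\dd f$. In particular, only the constants in $\B$ commute with $D$. In the non-irreducible case we do not claim that the full commutators $[D,f]$ generate a finite-dimensional calculus.

\bn
{\bf 6. High frequency limits}

\mn
The projections $\pi_n$ are not given by elements of $U$. The following lemma shows that the filtration can nevertheless be detected by elements of $U^+$ of bounded degree, up to a fixed shift.

\mn
{\bf Lemma 6.} {\it There is an integer $b\ge0$ with the following property. Let a weight $\mu$ and $\epsilon>0$ be given. Then there are a finite set of words $I$ with $\ell(\beta_I)>0$, an integer $a_0$, and for all large $n$ linear combinations $x_{n,1},\dots,x_{n,a_0}$ of the elements $\tau^{n\ell(\beta_I)}E_I$, with coefficients bounded in $n$, such that
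\begin{align}
\dist(u,V^{(n+b)})^2&\le\sum\nolimits_a\|x_{n,a}u\|^2,\label{t1}\\
\sum\nolimits_a\|x_{n,a}u\|^2&\le\epsilon^2\|u\|^2\quad\mbox{if }u\in V^{(n)},\label{t2}
\end{align}
for every $U$-module $V$ and every $L$-singular vector $u\in V$ of weight $\mu$.}

\mn
{\bf Proof.} We use the vectors $\xi_j$ of Subsection 3.2. The constants $C$ may depend on $\mu$, but not on $n$, $V$ or $u$.

\sn
{\it Step 1: the coefficients of $\xi_j$.} Let $y\in V_\nu$ have weight $\nu-\beta$. If $\beta\neq0$, there are no singular vectors of this weight. So Lemma 2 and induction on $\hgt\,\beta$ give
$$
\|y\|^2\le C_\beta\,q^{(\nu,\beta)}\sum\nolimits_{\beta_I=\beta}|\langle F_Iv_\nu,y\rangle|^2 .
$$
Hence a unit vector $y$ of this weight is a combination of the vectors $q^{(\nu,\beta)/2}F_Iv_\nu$ with coefficients bounded in $n$. By (\ref{psi}), $\Psi(y)$ is then a combination of the vectors $q^{(\nu,\beta)}E_Iu=\tau^{n\ell(\beta)}E_Iu$ with bounded coefficients which do not depend on $u$. For fixed $j\ge1$ it follows that $\|\xi_j\|^2$ is a sum $\sum_a\|x_{n,a}u\|^2$ of the form described in the lemma.

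\sn
{\it Step 2: a distance estimate.} We claim that there is $R$, depending only on $G$ and $q$, such that
\begin{equation}\label{dist}
\dist(u,V^{(n)})^2\le CR^{2t}\sum\nolimits_{|j-t|\le m_0}\|\xi_j\|^2\qquad\mbox{for }m_0<t\le n-m_0 .
\end{equation}
Put $y=\xi_0+\dots+\xi_t$. Taking the coefficient of $v_\nu$ is a contraction. It sends $y$ to $u$ and the singular vectors of weight $\kappa$ into $V^{(n)}$. By Lemma 2 it suffices to estimate $q^{(\kappa,\beta_I)/2}\|\Delta(E_I)y\|$ for $1\le|I|\le m_0$.

By (\ref{rec}) each $\Delta(E_i)y$ is concentrated in depth $t$. Each further factor lowers the depth by $0$ or $1$. So $\Delta(E_I)y$ lies in depths $>t-m_0$, and
$$
\|\Delta(E_I)y\|\le\sum\nolimits_{t-m_0<j\le t}\|\Delta(E_I)\xi_j\| .
$$
Now $\Delta(E_I)$ is a fixed combination of terms $E_{I'}K_{-\beta_{I''}/2}\otimes E_{I''}K_{\beta_{I'}/2}$, where $I'$ and $I''$ are complementary subwords of $I$. Below, $R_1$ denotes constants depending only on $G$ and $q$. On $\xi_j$ the two factors $K$ contribute at most $CR_1^tq^{(\nu,\beta_{I'})/2}$. By (\ref{rec}) we may replace $(E_{I'}\otimes1)\xi_j$ by the reversed word acting on the second factor of $\xi_{j+\ell(\beta_{I'})}$. This costs a factor $Cq^{-(\nu,\beta_{I'})/2}$. Finally, $E_i$ has norm at most $R_1^tq^{-(\nu,\alpha_i)/2}$ on the vectors of depth $\le2t$ in $V_\nu$. This follows from the $sl_2$-bound in the proof of Lemma 4, because a vector of weight $\nu-\beta$ is annihilated by $E_i^{\hgt\,\beta+1}$. Altogether
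$$
\|\Delta(E_I)\xi_j\|\le CR^tq^{-(\nu,\beta_I)/2}\sum\nolimits_{j\le j'\le j+m_0}\|\xi_{j'}\|,
$$
and (\ref{dist}) follows.

\sn
{\it Step 3: if $u\in V^{(n)}$, the singular vector $\xi=\sum\xi_j$ satisfies $\|\xi\|\le C\|u\|$.} We may assume that $u\ne0$ and $\dim V<\infty$. Let $T$ be the projection onto the submodule $V_\kappa\subseteq V\otimes V_\nu$ generated by $\xi$. Put $d_\lambda=\Tr_{V_\lambda}K_{-2\rho}$. The series $\sum_\beta q^{2(\rho,\beta)}\dim U^+_\beta$ converges, so $1\le q^{2(\rho,\lambda)}d_\lambda\le C$ for all $\lambda$. The partial quantum trace $(\Tr\otimes\id)((K_{-2\rho}\otimes1)T)$ is an endomorphism of the simple module $V_\nu$. It therefore equals $d_\kappa/d_\nu$.

Let $T_\beta$ be the projection onto the weight space $\nu-\beta$ of $V_\nu$. The positive operator $\Delta(K_{-2\rho})T$ has the eigenvector $\xi$ with eigenvalue $q^{-2(\rho,\kappa)}$. Hence
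$$
q^{-2(\rho,\kappa)}\frac{\|(1\otimes T_\beta)\xi\|^2}{\|\xi\|^2}\le\Tr\big((1\otimes T_\beta)\Delta(K_{-2\rho})T\big)=\frac{d_\kappa}{d_\nu}\,q^{-2(\rho,\nu-\beta)}\,\Tr\,T_\beta .
$$
Thus $\|(1\otimes T_\beta)\xi\|^2\le Cq^{2(\rho,\beta)}\dim U^+_\beta\,\|\xi\|^2$. So there is $j_0$, independent of $n$ and $u$, with $\|\xi\|^2\le2\sum_{j\le j_0}\|\xi_j\|^2$. By Step 1 and Lemma 4(ii) the last sum is at most $C\|u\|^2$.

\sn
{\it Step 4: passing from $n$ to $n+b$.} Let $\nu'=b\varpi$, and let $\iota:V_{\nu+\nu'}\to V_\nu\otimes V_{\nu'}$ be the isometric embedding with $\iota v_{\nu+\nu'}=v_\nu\otimes v_{\nu'}$. Let $\gamma z\in V_\nu$ be the coefficient of $v_{\nu'}$ in $\iota z$. For $z=xv_{\nu+\nu'}$ with $x\in U^-_{-\beta}$ we have $\gamma z=q^{(\nu',\beta)/2}xv_\nu$. Under the isometric embedding into $V_{\nu'}\otimes V_\nu$ the corresponding coefficient is $q^{-(\nu',\beta)/2}xv_\nu$, and its norm is at most $\|z\|$. Therefore
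$$
\|\gamma z\|\le q^{(\nu',\beta)}\|z\|=\tau^{b\ell(\beta)}\|z\| .
$$
Let $\xi'_j$ be the vectors attached to $u$ and $n+b$. If $u\in V^{(n)}$, then $(1\otimes\gamma^\ast)\xi=(1\otimes\iota^\ast)(\xi\otimes v_{\nu'})$ is singular with leading term $u\otimes v_{\nu+\nu'}$. So it equals $\sum\xi_j'$, and Step 3 gives
$$
\|\xi'_j\|\le C\tau^{bj}\|u\| .
$$
Choose $b$ with $R\tau^b<1$. By Step 1 the right-hand side of (\ref{dist}) for $n+b$ has the form $\sum_a\|x_{n,a}u\|^2$, which gives (\ref{t1}). For $u\in V^{(n)}$ it is at most $C(R\tau^b)^{2t}\|u\|^2$. This gives (\ref{t2}) if $t$ is fixed large enough.\qed

\mn
We now pass to the limit. Fix a sequence of integers $n_p\to\infty$ and a free ultrafilter on the indices $p$. For a type $\zeta$ and $n\in\Z$, let $\Hh_{\zeta,n}$ be the Hilbert space ultraproduct of the $\zeta$-isotypic parts of $\pi_{n_p+n}\A$. Let $\D$ be the algebraic direct sum of all $\Hh_{\zeta,n}$ and $\Hh$ its completion. Let $\Hh^{(n)}$ be the closed span of the $\Hh_{\zeta,n'}$ with $n'\le n$.

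For $x\in U_{\le m}$ the sequence $(\tau^{mn_p}x)_p$ defines an operator on $\D$, by Lemma 4(ii). It changes $n$ by a bounded amount and has norm at most $C_\zeta\tau^{-mn}$ on $\Hh_{\zeta,n}$. It vanishes if $x\in U_{\le m-1}$. So $\D$ is a unitary $\Ss$-module. We call it a {\it limit module}.

The bounded coefficients in Lemma 6 converge along the ultrafilter. Hence for all $n\in\Z$, $\mu$ and $\epsilon>0$ there are finitely many $x_a\in\mathcal I_0$ such that
\begin{equation}\label{test}
\dist(u,\Hh^{(n+b)})^2\le\sum\nolimits_a\|x_au\|^2,\qquad\sum\nolimits_a\|x_au\|^2\le\epsilon^2\|u\|^2\ \mbox{ if }u\in\Hh^{(n)},
\end{equation}
for all $L$-singular vectors $u\in\D$ of weight $\mu$.

By a {\it band operator} we mean a bounded operator on $\Hh$ which preserves types and changes $n$ by at most a fixed number, its width. Such an operator preserves $\D$.

\mn
{\bf Lemma 7.} {\it In every limit module there are projections $1=\Pi_{m_0}\ge\dots\ge\Pi_1\ge\Pi_0=0$. They are band operators commuting with $\Ss$, and $\mathcal I_k\Pi_k\D=0$. For $k\ge1$ they have the following properties.

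\sn
{\rm(i)} The operator $c_k$ is essentially self-adjoint on $\Pi_k\D$, and $\Pi_{k-1}$ is the projection onto the kernel of its closure.

\sn
{\rm(ii)} For every bounded Borel function $g$, the operator $g(c_k)\Pi_k$ is a band operator commuting with $\Ss$. Its width is bounded independently of $g$.

\sn
{\rm(iii)} For given $\zeta$ and $\epsilon>0$, the projection $1_{[\epsilon,\infty)}(c_k)\Pi_k$ vanishes on $\Hh_{\zeta,n}$ for all sufficiently negative $n$.}

\mn
{\bf Proof.} For a symmetric operator $T$ on an inner product space put $r(T,u)=\limsup_j\|T^ju\|^{1/j}$. Then
\begin{equation}\label{rad}
\|Tu\|\le r(T,u)\|u\|,\qquad r(T,xu)\le r(T,u),
\end{equation}
where $x$ is any operator which has an adjoint and commutes with $T$. The first inequality holds because $\|T^ju\|$ is logarithmically convex in $j$. The second follows from $\|T^jxu\|^2=\langle T^{2j}u,x^\ast xu\rangle$.

Suppose that $\Pi_k$ has been constructed, $k\ge1$. By Lemma 3, $c=c_k$ commutes with $\Ss$ on $\Pi_k\D$. Let $u\in\Pi_k\D$ be a weight vector. We first show that $r(c,u)<\infty$.

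Let $a$ be a word in the generators and $x$ a generator. Then $r(x^\ast x,au)<\infty$. For $x\in U_L$ this is clear, and for horizontal $x$ it follows from Lemma 4(i) and (\ref{contr}). Let $y=g(c)u$ with a polynomial $g$. Since $ay=g(c)au$, (\ref{rad}) gives
$$
\|xay\|^2\le r(x^\ast x,au)\,\|ay\|^2 .
$$
By induction on the length of $a$ we get $\|ay\|\le C_a\|y\|$, with $C_a$ independent of $g$. In particular $\|cy\|\le C\|y\|$ for all such $y$. So $r(c,u)<\infty$.

It follows that $c$ is essentially self-adjoint on $\Pi_k\D$. By (\ref{rad}) the spectral measures of all vectors $xu$, $x\in\Ss$, are supported in the same interval $[0,r(c,u)]$. Hence for each polynomial $g$ there is a constant $C_g$ with
$$
\|xg(c)u\|=\|g(c)xu\|\le C_g\|xu\|\quad\mbox{for all }x\in\Ss .
$$
Now let $u$ be $L$-singular and $u\in\Hh^{(n)}$. Then (\ref{test}) yields $\dist(g(c)u,\Hh^{(n+b)})\le C_g\epsilon\|u\|$ for every $\epsilon>0$. As $c$ commutes with $U_L$, we conclude that
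\begin{equation}\label{band}
g(c)\big(\Pi_k\D\cap\Hh^{(n)}\big)\subseteq\Hh^{(n+b)}\quad\mbox{for all polynomials }g .
\end{equation}

On finitely many given vectors of $\Pi_k\D$, a bounded Borel function of $c$ can be approximated by polynomials, because their spectral measures have compact support. So (\ref{band}) holds for bounded Borel functions $g$ too. Applying it to $g$ and $\bar g$, we see that $g(c)\Pi_k$ is a band operator whose width exceeds that of $\Pi_k$ by at most $b$. The same approximation gives $\langle g(c)\Pi_ku,x^\ast v\rangle=\langle g(c)\Pi_kxu,v\rangle$ for $u,v\in\D$ and $x\in\Ss$. This proves (ii).

On the vectors of type $\zeta$ in $\D\cap\Hh^{(n)}$ the operator $c$ has norm at most $C_\zeta\tau^{-2kn}$. For $u\in\Hh_{\zeta,n}$, (\ref{band}) therefore implies $r(c,\Pi_ku)\le C_\zeta\tau^{-2kn}$. This tends to $0$ as $n\to-\infty$, which proves (iii).

Define $\Pi_{k-1}$ by (i). By (ii) and Lemma 3 it has the required properties, so the induction continues. At the end $\mathcal I_0$ annihilates $\Pi_0\D$. By (\ref{test}) every $L$-singular vector of $\Pi_0\D$ lies in all spaces $\Hh^{(n)}$, $n\in\Z$, and so it is zero. Hence $\Pi_0=0$.\qed

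\mn
Consider formal sums $v=\sum_{n\in\Z}v_n$ with $v_n\in\bigoplus_\zeta\Hh_{\zeta,n}$, in which finitely many types occur. We call $v$ {\it tempered} if $\|v_n\|=O(R^{|n|})$ for some $R$, and {\it rapid} if this holds for all $R>0$. The algebra $\Ss$ and the band operators act on both kinds of vectors. The rapid vectors form a unitary $\Ss$-module.

Let $Q$ be a differential operator of order $(\theta,\theta')$ from $Z$ to $Z'$. A {\it tempered solution} is a $U_L$-linear map $v$ from $Z$ to the tempered vectors such that $\sigma(Q)v=0$. Note that $\sigma(Q)$ is the limit of the rescaled operators $Q_{n_p}$, where $Q_n=\tau^{-n\theta'}Q\tau^{n\theta}$. So sections $\psi_p\in\Gamma(Z)$ define a nonzero tempered solution in the limit module of $(n_p)$ if there is $R$ such that
\begin{equation}\label{seq}
\lim_p\|\pi_{n_p}\psi_p\|=1,\quad\limsup_p\|\pi_{n_p+i}\psi_p\|\le R^{|i|},\quad\lim_p\|\pi_{n_p+i}Q_{n_p}\psi_p\|=0
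\end{equation}
for every $i\in\Z$.

\mn
{\bf Lemma 8.} {\it If $Q$ satisfies the Rockland condition, then no limit module has a nonzero tempered solution.}

\mn
{\bf Proof.} We prove the following statement by induction on $k$, for all limit modules at once: a tempered solution $v$ with $c_jv=0$ for all $j>k$ is zero. The case $k=m_0$ is the lemma.

Such a $v$ satisfies $\Pi_kv=v$. Indeed, suppose that $j>k$ and $\Pi_jv=v$. With $g(x)=x^{-1}1_{[\epsilon,\infty)}(x)$ we have $1_{[\epsilon,\infty)}(c_j)\Pi_jv=g(c_j)\Pi_jc_jv=0$. The widths are bounded, so we may let $\epsilon\to0$ in each component. This gives $\Pi_{j-1}v=v$. Since $\Pi_0=0$, the case $k=0$ follows.

Let $k\ge1$ and suppose that $v\ne0$. By the induction hypothesis the solution $\Pi_{k-1}v$ is zero. Hence $\Pi v\ne0$ for some projection $\Pi=1_{[\epsilon,1/\epsilon]}(c_k)\Pi_k$. We replace $v$ by the solution $\Pi v$. By Lemma 7(iii), $v_n=0$ for all sufficiently negative $n$. The rapid vectors in the range of $\Pi$ form a unitary $\Ss$-module on which $c_k$ is injective. This module is nondegenerate, so by the Rockland condition $v$ is not rapid.

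Put $a_n=\|\tau^{-n\theta}v_n\|$. There is $R_0>1$ such that $a_n\le CR_0^{|n|}$ for all $n$, and $a_{n'}\ge R_0^{-n'}$ for infinitely many $n'>0$. Fix $R>R_0$. For each such $n'$ choose $t$ which maximizes $a_tR^{-|t-n'|}$. Then
$$
a_t>0,\qquad a_{t+i}\le R^{|i|}a_t\quad\mbox{for all }i\in\Z .
$$
Also $t\to\infty$ as $n'\to\infty$, because $a_tR^{-|t-n'|}\ge R_0^{-n'}$. We obtain a sequence $t_p\to\infty$ of such indices. Put $v^p=\tau^{-t_p\theta}v/a_{t_p}$. Its component at $t_p$ has norm $1$, and its component at $t_p+i$ has norm at most $R_2^{|i|}$ for a fixed $R_2$. It is annihilated by $\tau^{-t_p\theta'}\sigma(Q)\tau^{t_p\theta}$ and by the $c_j$ with $j>k$. Since $c_k\Pi$ is a band operator, the component of $\tau^{2kt_p}c_kv^p$ at $t_p+i$ tends to zero for each fixed $i$.

For each $p$, represent the components of $v^p$ at $t_p+i$, $|i|\le p$, by sequences of sections. Choose an index $p'$ with $n'_p:=n_{p'}+t_p\ge p$ at which the finitely many norms just considered that depend only on these components are reproduced up to $1/p$. Let $\psi_p$ be the sum of the representatives at the index $p'$. Then (\ref{seq}) holds for the sequence $(n'_p)$. Moreover $\pi_{n'_p+i}\tau^{2jn'_p}c_j\psi_p\to0$ for all $i$ and all $j\ge k$. So the limit module of $(n_p')$ has a nonzero tempered solution annihilated by all $c_j$ with $j\ge k$. This contradicts the induction hypothesis.\qed

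\bn
{\bf 7. Proofs of Theorems 1, 2 and 3}

\mn
{\bf Proof of Theorem 1.} The blocks are orthogonal for all Sobolev norms. If (\ref{main}) fails, there are therefore nonzero sections $\varphi_p$ in pairwise distinct blocks with $\|Q\varphi_p\|_{s+\theta'}\le p^{-1}\|\varphi_p\|_{s+\theta}$. Fix $p$ and put
$$
a_n=\|\pi_n\varphi_p\|_{s+\theta},\qquad b_n=\|\pi_nQ\varphi_p\|_{s+\theta'} .
$$
Call $n$ {\it good} if $a_n>0$ and $a_{n+i}\le2^{|i|}a_n$ for all $i$. For any $n$, an index $n'$ which maximizes $2^{-|n-n'|}a_{n'}$ is good and satisfies $a_n\le2^{-|n-n'|}a_{n'}$. Hence $\sum_na_n^2\le2\sum_{n\ {\rm good}}a_n^2$, and
$$
\sum_{n\ {\rm good}}\ \sum_i2^{-|i|}b_{n+i}^2\le3\sum_nb_n^2\le6p^{-2}\sum_{n\ {\rm good}}a_n^2 .
$$
So there is a good index $n_p$ with $\sum_i2^{-|i|}b_{n_p+i}^2\le6p^{-2}a_{n_p}^2$. By (\ref{dim}) each $\pi_n$ vanishes on all but finitely many blocks, so $n_p\to\infty$. The sections $\psi_p=\tau^{-n_p(s+\theta)}\varphi_p/a_{n_p}$ satisfy (\ref{seq}). This contradicts Lemma 8 and proves (\ref{main}).

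The operator $\Lambda^2=1+c_1$ has order $2$ and symbol $c_1$. Let $M$ be a nondegenerate unitary $\Ss$-module, and let $\varphi\in\Gamma(Z,M)$ satisfy $c_1\varphi=0$. By (\ref{cas}) the horizontal $E_j$ annihilate the $U_L$-module $\varphi(Z)$. By (\ref{contr}) so do the horizontal $F_j$. Hence $\varphi=0$, and $\Lambda^2$ satisfies the Rockland condition.

As $\Lambda^2$ is invertible on each block, (\ref{main}) and Lemma 4(iii) show that $\|\Lambda^2\varphi\|_s$ and $\|\varphi\|_{s+2}$ are equivalent on $\Gamma(Z)$ for every $s$. So $\|\Lambda^s\varphi\|$ and $\|\varphi\|_s$ are equivalent for $s\in2\Z$. By interpolation they are equivalent for all $s$.\qed

\mn
{\bf Proof of Theorem 2.} We apply Theorem 1 to the differential operator
$$
Q\psi=(\dd\Lambda^{2e}\psi,\ \dd^\ast\psi)
$$
from $Z_\bullet$ to $Z_\bullet\oplus Z_\bullet$. It has order $(\theta,\theta')$ with $\theta=1+e$ and $\theta'=(-e)\oplus e$.

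To check the Rockland condition, let $M$ be nondegenerate and let $\psi\in\Gamma(Z_\bullet,M)$ satisfy $\dd c_1^e\psi=0$ and $\dd^\ast\psi=0$. Put $M_k=\{v\in M:\mathcal I_kv=0\}$, so that $M_{m_0}=M$ and $M_0=0$. Suppose that $\psi$ takes values in $M_k$ for some $k\ge1$. By Lemma 5 we have $c_k^{2j}c_1^e\psi=\dd\chi$ for some $j\ge1$ and some $\chi$. Therefore
$$
\langle c_k^j\psi,c_1^ec_k^j\psi\rangle=\langle\psi,\dd\chi\rangle=\langle\dd^\ast\psi,\chi\rangle=0 .
$$
The operator $c_1$ is positive, and it is injective on $\Gamma(Z_\bullet,M)$ by the preceding proof. So $c_k^j\psi=0$, and then $c_k\psi=0$ because $c_k$ is symmetric. By Lemma 3, $\psi$ takes values in $M_{k-1}$. Descending to $k=0$ we get $\psi=0$.

Now use (\ref{main}) with $s=0$ and $\psi=\Lambda^{-e}\varphi$. Outside finitely many blocks we obtain
$$
\|\Lambda\varphi\|^2\le C\big(\|\delta\varphi\|^2+\|\delta^\ast\varphi\|^2\big)=C\|D\varphi\|^2 .
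$$
On the other hand $D$ has analytic order $1$. Hence
\begin{equation}\label{equiv}
C^{-1}\tau^{-2N}\le1+D^2\le C\tau^{-2N}\quad\mbox{on }\Gamma(Z_\bullet).
\end{equation}
By (\ref{dim}) and Weyl's dimension formula, the number of eigenvalues $\le n$ of $N$ on $\Gamma(Z_\bullet)$ is finite and asymptotic to
$$
\dim Z_\bullet\cdot n^{2|\Phi|}\prod\nolimits_{\alpha\in\Phi}(\varpi,\alpha)^2/(\rho,\alpha)^2 .
$$
So $D$ has compact resolvent. Assertion (i) follows from (\ref{equiv}) and the min-max principle, since $(\varpi,\alpha)\log q=\ell(\alpha)\log\tau$.

Next let $f\in\B$. By Lemma 4(iii) the operator $T=[\Lambda^2,f]$ has analytic order $1$. Thus $T_s=\Lambda^{s-1/2}T\Lambda^{-s-1/2}$ is bounded for every $s$. From $T=\Lambda[\Lambda,f]+[\Lambda,f]\Lambda$ we get, by comparing matrix elements between eigenvectors of $\Lambda$,
$$
\Lambda^s[\Lambda,f]\Lambda^{-s}=\int_0^\infty\Lambda^{1/2}\exp(-t\Lambda)\,T_s\,\Lambda^{1/2}\exp(-t\Lambda)\,dt .
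$$
We have $\int_0^\infty\|\Lambda^{1/2}\exp(-t\Lambda)\varphi\|^2dt=\frac12\|\varphi\|^2$. So the integral has norm at most $\frac12\|T_s\|$, and $[\Lambda,f]$ has analytic order $0$. By the Leibniz rule $[\Lambda^j,f]$ has analytic order $j-1$ for all $j\in\Z$. Together with Lemma 4(iii) this shows that $[\delta,f]$ has analytic order $0$. Hence $[D,f]=[\delta,f]-[\delta,f^\ast]^\ast$ is bounded.

Finally, the exactness of $\X_\bullet$ gives $\sum_k(-1)^k{\rm ch}\,Z_k={\rm ch}\,Z\cdot\prod_{\alpha\in\Phi}(1-{\rm e}^\alpha)$. This is also the alternating character of $Z\otimes\bigwedge^\bullet\mathfrak u$, where $\mathfrak u=\bigoplus_{\alpha\in\Phi}\mathfrak g_\alpha$. The latter module defines the twisted Dolbeault complex of $G/L$. Branching multiplicities do not depend on $q$. So Lemma 1, applied to $G_q/L_q$ and to $G/L$, gives the equality of the pairings. The untwisted Dolbeault operator of a flag manifold has index $1$.\qed

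\mn
{\bf Proof of Theorem 3.} (i): Suppose that $D$ is such an operator. The form $\ell$ is constant on the weights of each simple $U_L$-module. The part of $D$ which preserves the value of $\ell$ has order $0$ and is bounded. We remove it, so that $D$ changes $\ell$ by $\pm1$. Passing to a direct summand, we may assume that the values of $\ell$ on $Z$ differ by integers.

Let $z$ be the element of the maximal torus $\mathbb T$ of $G$ with $z^\mu=\exp({\rm i}\pi\ell(\mu))$ for $\mu\in P$. It is central in $L$. On $Z$ it has at most two eigenvalues $\pm\omega$, with eigenspaces $Z^\pm$. The operator $D$ is odd for this decomposition. By Lemma 4(iii) it defines an even equivariant spectral triple. The virtual character $\chi={\rm ch}\,Z^+-{\rm ch}\,Z^-$ of $L$ satisfies $\chi(z)=\omega\dim Z\ne0$.

Let $\psi$ be any linear combination of characters of $L$. By Lemma 1, $\int_L\psi\chi\,\overline{{\rm ch}\,V_\lambda}=0$ for almost all $\lambda$. By Weyl's integration formula this integral equals $\int_G\Xi\ \overline{{\rm ch}\,V_\lambda}$, where $\Xi$ is the integrable class function given on regular $t\in\mathbb T$ by
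$$
\Xi(t)=\sum_{w\in W_L\backslash W}\frac{\psi(wt)\chi(wt)}{J(wt)},\qquad J(t)=\prod_{\alpha\in\Phi}|1-t^\alpha|^2 .
$$
So $\Xi$ is a finite combination of characters of $G$, and hence it is bounded.

Since $W_L$ fixes $z$, we can choose $\psi$ with $\psi(z)=1$ which vanishes to order $2|\Phi|$ at all other points of $Wz$. Let $t=z\exp(sH)$ with $H$ regular, and let $s\to0$. The terms with $wz\ne z$ stay bounded. In the terms with $wz=z$ the numerators tend to $\chi(z)\neq0$, while the denominators are positive and tend to $J(z)$. As $G/L$ is not irreducible, some root has $\ell(\alpha)=2$, and so $J(z)=0$. Thus $\Xi$ is unbounded, which is a contradiction.

\sn
(ii): Suppose that all these operators are compact. We regard $a\in\A$ also as a functional on $U$. On $\A\otimes\C^k$ we have
$$
S(a_{(1)})\big(Da_{(2)}-(K_\eta\triangleright a_{(2)})D\big)=(a\otimes\id)\big(\Delta(D)-K_\eta\otimes D\big).
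$$
The operator $D$ is invertible on $V_\lambda\otimes\C^k$ for large $\lambda$, and the norm of the inverse tends to $0$. For fixed $\mu$ it follows that the norm of $T=(\Delta(D)-K_\eta\otimes D)(1\otimes D^{-1})$ on $V_\mu\otimes V_\lambda\otimes\C^k$ tends to $0$ as $\lambda\to\infty$.

Put $X=DK_{-\eta}$. Then $\Delta(X)-1\otimes X=T(K_{-\eta}\otimes X)$. Let $\|X\|_\lambda$ denote the norm on $V_\lambda\otimes\C^k$. Since $V_{\lambda+\mu}\subseteq V_\mu\otimes V_\lambda$, we get $\|X\|_{\lambda+\mu}\le(1+o(1))\|X\|_\lambda$. We apply this to the fundamental weights $\mu$. It shows that each entry $x$ of $X$ is {\it subexponential}, that is, $\|x\|_\lambda=O(\exp(\epsilon|\lambda|))$ for all $\epsilon>0$.

The constituents of $V_\mu\otimes V_\lambda$ have highest weights at bounded distance from $\lambda$. So $(a\otimes\id)\Delta(x)$ and $(\id\otimes a)\Delta(x)$ are subexponential for all $a\in\A$. Because $\A$ separates the points of $U$, the same is true for every linear functional $a$ on $U$.

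Expand $x$ in a basis of elements $y=y_-K_\zeta y_+$ with $y_-\in U^-_{-\beta}$ and $y_+\in U^+_\gamma$. Among those which occur, take any $y$ for which $\hgt(\beta+\gamma)$ is maximal. The coefficients of $y$ in the first and in the second factor of $\Delta(x)$ are nonzero multiples of $K_{\zeta+(\beta+\gamma)/2}$ and $K_{\zeta-(\beta+\gamma)/2}$. An element $K_{\zeta'}$ is subexponential only if $\zeta'=0$. Hence $\zeta=\beta=\gamma=0$, and $x$ is a scalar.

Thus $D$ is $K_\eta$ times a constant matrix. It is then bounded on the infinite-dimensional subspace of weight zero, so its resolvent is not compact. This contradiction completes the proof.\qed

\end{document}
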